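\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\def\Hom{\operatorname{Hom}}
\def\RHom{\operatorname{RHom}}
\def\Tor{\operatorname{Tor}}
\def\Sym{\operatorname{Sym}}
\def\Spec{\operatorname{Spec}}
\def\fib{\operatorname{fib}}
\def\cone{\operatorname{cone}}
\def\pd{\operatorname{pd}}
\def\depth{\operatorname{depth}}
\def\Df{\mathrm{D}^{\mathrm f}}
\def\LL{\mathbb L}
\def\lt{\otimes^{\mathrm L}}
\def\m{\mathfrak m}
\def\p{\mathfrak p}
\def\q{\mathfrak q}
\def\C{\mathcal C}
\def\F{\mathcal F}

\begin{document}

\title{Finite Tate resolutions in positive characteristic}
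\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every positive characteristic we construct surjections of local rings whose acyclic closures have finitely many variables, the last of arbitrarily large degree. Thus the analogue for Tate resolutions of Quillen's conjecture on the cotangent complex is false in positive characteristic. The main tool is an approximation theorem on the punctured spectrum.
\end{abstract}
\maketitle

\section{Introduction}

In 1957 Tate \cite{Tate} showed that a quotient $S=R/I$ of a commutative Noetherian ring has a free resolution obtained from $R$ by adjoining exterior variables in odd degrees and divided power variables in even degrees. Suppose that $R$ is local, and that the variables of each degree kill a minimal generating set of the homology that remains, starting with $I$. The resulting algebra is unique up to isomorphism and is called the {\it acyclic closure} of $R\to S$; see \cite{GL}. We call it {\it finite} if it has finitely many variables. Two theorems restrict the degrees that can occur in a finite acyclic closure. The first is due to Tate and Gulliksen.

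\begin{thm}\cite{Tate,Gu}
The acyclic closure of the residue field of a local ring $R$ is finite if and only if $R$ is a complete intersection. In that case all its variables have degree at most two.
\end{thm}

The second is due to Iyengar. A surjection $R\to S$ of local rings with residue field $k$ is {\it large} if $\Tor^R(k,k)\to\Tor^S(k,k)$ is surjective.

\begin{thm}\cite{Iy}
If the variables in the acyclic closure of a large homomorphism have a maximal degree, then this degree is one or is even.
\end{thm}

The ideals that need no variables beyond degree two are the quasi-complete intersection ideals \cite{AHS}. One asks whether they are the only source of finite acyclic closures.

\begin{ques}\label{ques}
If the acyclic closure of a surjection of local rings is finite, do all its variables have degree at most two?
\end{ques}

In residue characteristic zero the acyclic closure computes the cotangent complex, and Question \ref{ques} is a form of Quillen's conjecture \cite[(5.6)]{Qu} that a cotangent complex of finite projective dimension has projective dimension at most two. That conjecture is known for maps of finite flat dimension \cite{Av} and for algebra retracts \cite{AI}, and Sch\"urg \cite{Sc} has recently proved it in positive residue characteristic. There, however, the acyclic closure does not compute the cotangent complex, so his theorem leaves Question \ref{ques} open. We show that the answer is negative in every positive characteristic.

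\begin{thma}
Let $k$ be an uncountable field of characteristic $p>0$, and let $n\ge2$ be even. There are a local $k$-algebra $R$, essentially of finite type and of dimension $4n+1$, and an Artinian quotient $S$ of $R$, whose acyclic closure is
$$
R\langle x_1,\dots,x_{4n+2},\ y_1,\dots,y_{3n+2},\ z,\ w\rangle
$$
with $|x_j|=1$, $|y_i|=2$, $|z|=n+1$ and $|w|=2n+2$.
\end{thma}

Theorem A follows quickly from the next result. Let $A$ be the local ring at the origin of the complete intersection $ba=0$, where $b$ is a generic $(3n+2)\times(4n+2)$ matrix and $a$ is a generic column. Put $B=A/(a)$.

\begin{thmb}
There is a module-finite local $A$-algebra $R$ such that $S=R/(a)R$ is Artinian and $\Tor^A(B,R)\cong S[u]/(u^2)$ with $|u|=n$.
\end{thmb}

It is easy to find a simplicial commutative ring with this property. The work lies in removing its higher homotopy without losing the property.

Section 2 fixes notation. Section 3 contains the approximation theorem. As in the spherical approximations of Auslander and Bridger \cite{AB} and their relative version \cite{Ta}, we remove one homology module at a time by extensions with objects of a given class. The difficulty is that suitable objects are given only on open subsets of the punctured spectrum. Section 4 constructs an algebra to which the theorem applies. It starts from perfect complexes whose supports violate the dimension inequality. Modules of this kind were found by Ma \cite{Ma} and studied further by KC \cite{KC}, using the example of Dutta, Hochster and McLaughlin \cite{DHM}. We obtain ours by the $K$-theoretic method of Roberts and Srinivas \cite{RS}. Theorems A and B are proved in Section 5.

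\section{Basic definitions}

Complexes are indexed homologically. We write $\inf X$ for the lowest degree in which $X$ has homology, and call $X$ {\it connective} if $\inf X\ge0$. We put $\fib\varphi=(\cone\varphi)[-1]$.

A {\it derived ring} is a simplicial commutative ring, regarded as an object of the associated $\infty$-category. Its homotopy groups are written $H_i$, and it is {\it discrete} if $H_i=0$ for $i>0$. We denote cotangent complexes by $\LL$ and trivial extensions by $\ltimes$. We use the following standard facts about a derived algebra $R$ over a ring $A$; see \cite[Chapter 25]{Lu}.
\begin{enumerate}
\item[(D1)] Given $R\to O$ and a connective $O$-module $G$, lifts $R\to O\ltimes G$ correspond to $R$-linear morphisms $\LL_{R/A}\to G$.
\item[(D2)] A morphism $\delta:\LL_{R/A}\to G[1]$ with $G$ connective defines a {\it square-zero extension} $R^\delta\to R$ with fiber $G$, on which $R^\delta$ acts through $R$. This is functorial in $(R,G,\delta)$, and $\delta$ restricts to zero on $\LL_{R^\delta/A}$.
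\item[(D3)] If $R'\to R$ has connective fiber $F$ with $\inf F=j$, then the natural morphism $R\lt_{R'}F[1]\to\LL_{R/R'}$ is bijective on $H_i$ for $i\le j+1$.
\item[(D4)] If $A$ is Noetherian and each $H_i(R)$ is a finitely generated $A$-module, then $\LL_{R/A}$ is almost perfect. So is every $R$-module with finitely generated total homology. Morphisms from an almost perfect module commute with uniformly bounded filtered colimits, and hence with localization of a bounded target.
\end{enumerate}

From now on $k$ and $n$ are as in Theorem A. Set
$$
d=4n+1,\qquad m=d+1,\qquad c=m-n,
$$
$$
A=\Big(k[a_j,b_{ij}\mid 1\le i\le c,\ 1\le j\le m]\Big/\big(\textstyle\sum_j b_{ij}a_j\mid 1\le i\le c\big)\Big)_{(a,b)}.
$$
Then $A$ is a complete intersection of dimension $cm+n$, and $B=A/(a)$ is regular of dimension $cm$. We write $\Phi=B\lt_A-$.

Put $\p=(b,a_m)$. The subring $Q=k[a_1,\dots,a_d]_{(a_1,\dots,a_d)}$ of $A$ maps isomorphically onto $A/\p$. Let $\m$ be its maximal ideal, and let $U=\Spec Q\setminus\{\m\}$. Let $\F$ be the set of linear forms $\sum_{j=1}^d\lambda^{j-1}a_j$ with $\lambda\in k$. Any $d$ of them generate $\m$, so a prime in $U$ contains fewer than $d$ of them. For $f\in\F$ the ring $A_f$ is regular, by the Jacobian criterion.

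\begin{defn}
(1) A {\it marked algebra} is a derived $A$-algebra $\Lambda$ together with a class $u\in H_n(\Phi\Lambda)$, such that $H(\Lambda)$ is finitely generated over $Q$ and $H_0(\Lambda)_{\rm red}=A/\p$. Morphisms of marked algebras preserve $u$. We denote by $\Df(\Lambda)$ the derived category of $\Lambda$-modules with finitely generated total homology.

(2) An object $G\in\Df(\Lambda)$ is {\it good} if $H_i(\Phi G)=0$ for $i\ne0,n$ and $u:H_0(\Phi G)\to H_n(\Phi G)$ is bijective. A marked algebra is {\it good} if it is good as a module over itself.

(3) A class $\C\subseteq\Df(\Lambda)$ is {\it closed under perturbations} if, for $\varphi:X\to Y$ in $\Df(\Lambda)$ and $\psi\in\m\Hom(X,Y)$, the condition $\fib\varphi\in\C$ implies $\fib(\varphi+\psi)\in\C$.
\end{defn}

Theorem B asks for a good algebra that is discrete.

\begin{lem}\label{basic}
Let $\Lambda$ be a marked algebra.
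\begin{enumerate}
\item[{\rm(1)}] The good $\Lambda$-modules are closed under extensions and perturbations.
\item[{\rm(2)}] A good module $G$ is connective and satisfies $\pd_QG\le d$.
\item[{\rm(3)}] If $\Lambda$ is good, then $u$ lifts to every square-zero extension of $\Lambda$ by a good module, and any lift makes that extension a good algebra.
\end{enumerate}
\end{lem}

\begin{proof}
Since $n\ge2$, an extension of good modules yields short exact sequences on $H_0\Phi$ and on $H_n\Phi$. The five lemma gives closure under extensions, and the same argument gives (3). The ideal $\m$ maps to zero in $H_0(\Phi\Lambda)$, so $\Phi(\varphi+\psi)=\Phi(\varphi)$ as morphisms of $\Phi\Lambda$-modules. This finishes (1).

Nakayama's lemma gives $\inf G=\inf\Phi G\ge0$. The homology of $k\lt_AG=k\lt_B\Phi G$ vanishes above degree $cm+n=\depth A$. By the Auslander--Buchsbaum formula for complexes, $\depth_QG=\depth_AG\ge0$, and hence $\pd_QG\le d$.
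\end{proof}

\section{The approximation theorem}

We begin with two general position statements. They are versions for $U$ of theorems of Forster \cite{Fo} and of Eisenbud and Evans \cite{EE}.

\begin{lem}\label{general}
Let $M$ be a finitely generated $Q$-module, and write $M(\q)=M\otimes_Q\kappa(\q)$.
\begin{enumerate}
\item[{\rm(1)}] If $\dim M(\q)\le g$ for all $\q\in U$, then some $dg$ elements generate $M$ at every point of $U$.
\item[{\rm(2)}] Let $N\subseteq M$ be a submodule whose image spans a subspace of dimension at least $d$ in $M(\q)$ for all $\q\in U$. Then every coset $v+N$ contains an element that is nonzero in $M(\q)$ for all $\q\in U$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $g$ general $k$-linear combinations of a set of generators. They generate $M$ at the generic points of its support in $U$. Pass to the quotient and repeat.

(2) Let $v_0=v$, and let $v_1,\dots,v_r$ generate $N$. Write $s(\q)$ for the dimension of the span of $v_0,\dots,v_r$ in $M(\q)$. Then
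$$
s(\q)\ge\min\{r+1,\dim Q/\q\}\quad\text{for all }\q\in U.
$$
If $r\ge1$, we claim that for general $\lambda_i\in k$ the elements $v_i+\lambda_iv_r$, $0\le i<r$, satisfy this condition with $r-1$ in place of $r$. Iterating the claim proves (2).

The dimension of the span drops by at most one, so only primes with $s(\q)=\dim Q/\q\le r$ matter. For $e\le r$, the set $\{s\le e\}$ is constructible and contains only primes with $\dim Q/\q\le e$. Thus finitely many primes matter. At each of them $v_0,\dots,v_r$ are dependent, so a general choice of the $\lambda_i$ preserves the span.
\end{proof}

\begin{thm}\label{approx}
Let $\Lambda$ be a marked algebra. Let $\C$ be a class of connective objects of $\Df(\Lambda)$ that contains $0$ and is closed under extensions and perturbations. Assume that for uncountably many $f\in\F$ and every $1\le j\le d$ there is $C\in\C$ such that $\inf C_f\ge j$ and $\Lambda_f[j]$ is a direct summand of $C_f$. Then every connective $X\in\Df(\Lambda)$ fits into an exact triangle
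$$
X\to X'\to C\to X[1]
$$
with $C\in\C$ and $\inf X'_\q\ge d$ for all $\q\in U$.
\end{thm}

\begin{proof}
For $X\in\Df(\Lambda)$ put
$$
{\inf}_UX=\min_{\q\in U}\inf X_\q,\qquad \beta_l(X)=\max_{\q\in U}\dim H_l(\kappa(\q)\lt_QX).
$$
Through $H_0(\Lambda)\to Q$, a morphism $X\to\Lambda[j]$ induces a linear form on $H_j(X)\otimes_Q\kappa(\q)$. Let $\rho_j(X)$ be the minimum over $\q\in U$ of the dimension of the span of these forms. By Nakayama's lemma, a morphism $X\to\Lambda^g[j]$ is surjective on $H_j$ at $\q$ if and only if its $g$ forms are independent at $\q$.

\begin{claim*}
For each $1\le j\le d$ there are $Y_j\in\C$ with $\inf_UY_j\ge j$ and a morphism $Y_j\to\Lambda[j]$ that is surjective on $H_j$ over $U$.
\end{claim*}

Suppose that $Y_{l+1}$ has been found and that $\inf_UX\ge l$. By Lemma \ref{general}(1) there is a morphism $\Lambda^g[l]\to X$, with $g\le d\beta_l(X)$, that is surjective on $H_l$ over $U$. Define
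$$
X^+=\cone\big(Y_{l+1}^g[-1]\to\Lambda^g[l]\to X\big).
$$
There is an exact triangle $X\to X^+\to Y_{l+1}^g\to X[1]$, and we have
\begin{equation}\label{plus}
{\inf}_UX^+\ge l+1,\qquad \beta_i(X^+)\le\beta_i(X)+g\beta_i(Y_{l+1}),\qquad \rho_j(X^+)\ge\rho_j(X)\ \ (j>l).
\end{equation}
The last inequality holds because $\Hom(\Lambda[l],\Lambda[j])=0$, so that every morphism $X\to\Lambda[j]$ extends to $X^+$. Applying this construction for $l=0,\dots,d-1$ deduces the theorem from the claim.

We prove the claim by induction on $j$. For each $f$ in the hypothesis choose an object $C$ as there. Since there are uncountably many $f$, there is an integer $t$ such that, for infinitely many $f$, the chosen object has total Betti number at most $t$ over $Q$. Let $X$ be the direct sum of $r$ of these objects, belonging to distinct forms. A prime in $U$ contains fewer than $d$ of the forms. Therefore
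$$
\beta_l(X)\le dt\quad(l<j),\qquad \rho_j(X)\ge r-d.
$$
Apply the construction above for $l=0,\dots,j-2$. By \eqref{plus} we obtain $X_1\in\C$ with $\inf_UX_1\ge j-1$, $\rho_j(X_1)\ge r-d$ and $\beta_{j-1}(X_1)\le t'$, where $t'$ {\em does not depend on $r$}. Take $r=dt'+2d$.

Choose $\Lambda^g[j-1]\to X_1$, with $g\le dt'$, that is surjective on $H_{j-1}$ over $U$. Its cone $Z$ fits into an exact triangle
$$
X_1\to Z\xrightarrow{\varphi}\Lambda^g[j]\to X_1[1].
$$
As in \eqref{plus}, we have $\inf_UZ\ge j$ and $\rho_j(Z)\ge r-d\ge g+d$.

Evaluation on $e$ generators of the $Q$-module $H_j(Z)$ maps $\Hom(Z,\Lambda[j])$ onto a submodule $N$ of $Q^e$. We modify the components of $\varphi$ in turn. At the $i$th step, apply Lemma \ref{general}(2) to the quotient of $Q^e$ by the $i-1$ vectors already chosen and to the image of $\m N$. This produces $\psi\in\m\Hom(Z,\Lambda^g[j])$ such that the $g$ forms of $\varphi+\psi$ are independent at every point of $U$.

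The object $Y=\fib(\varphi+\psi)$ belongs to $\C$, and $Z_\q\cong Y_\q\oplus\Lambda_\q^g[j]$ for $\q\in U$. Hence $\inf_UY\ge j$. Moreover $\rho_j(Y)\ge1$, because $\rho_j(Z)>g$. Finitely many generators of $\Hom(Y,\Lambda[j])$ now give the required morphism from a direct sum of copies of $Y$.
\end{proof}

\section{Algebras admitting approximations}

In this section we construct a marked algebra that has many good modules and receives a morphism from a good algebra. The first step takes place over $A$.

\begin{prop}\label{perfect}
Let $f\in\F$ and $0\le j\le d-n$. There is a perfect $A$-complex $C$ supported in $V(\p)$ such that $C_f\cong Q_f[j]$ and $H_i(\Phi C)=0$ for $i\ne0$.
\end{prop}

\begin{proof}
Let $K$ be the Koszul complex of $A$ on all the $b_{ij}$, and put $P=A/(b)$. Then $H_l(K)$ is $P$-free of rank $\binom cl$. After inverting $a_m$, the $b_{il}$ with $l<m$ form a regular sequence generating $(b)$, so $K_{a_m}$ is the direct sum of its shifted homology modules. Hence some endomorphism $\varphi$ of $K$ induces $a_m^N$ on $H_0(K)$ and zero on the other homology. The cone of $\varphi+a_m^{N+1}$ is perfect and supported in $V(\p)$. Its homology is $P/(a_m^N)$ in degree zero and $(P/(a_m^{N+1}))^{\binom cl}$ in degree $l>0$. Over the regular ring $A_f$, its class in $K_0$ with supports in $V(\p)$ is therefore $-[Q_f]$.

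A theorem of Thomason and Trobaugh \cite[5.2.2]{TT} says that a perfect complex on an open subscheme of a Noetherian scheme, supported in a given closed set, extends to a perfect complex supported in that set as soon as its class in $K_0$ with supports extends. So there is a perfect complex $C$ supported in $V(\p)$ with $C_f\cong Q_f[j]$. It remains to correct $\Phi C$.

\begin{claim*}
Let $C$ be perfect and supported in $V(\p)$, with $C_f$ connective. There is a connective perfect complex $C'$ supported in $V(\p)$ with $C'_f\cong C_f$ and $H_i(\Phi C')\cong H_i(\Phi C)$ for $i>0$.
\end{claim*}

Write $f=\sum_{l\le d}\lambda_la_l$. In the list of the entries of $b$, replace $b_{1m}$ by $b_{1m}-a_m$, and $b_{2l}$ by $b_{2l}-\lambda_lf$ for $l\le d$. Modulo the new list, the first two equations of $A$ read $a_m^2=f^2=0$. Thus the list defines $V(\p,f)$. Let $K_N$ be the Koszul complex on its $N$th powers. Then $\Phi K_N$ has homology only in degree zero.

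Suppose that $l=\inf C<0$. The colimit of the groups $\Hom(K_N[l],C)$ is $H_l(\mathrm R\Gamma_{(f)}C)$, and this maps onto the $f$-power torsion module $H_l(C)$. So some morphism $K_N^g[l]\to C$ is surjective on $H_l$. Passing to its cone raises $\inf C$, and changes neither $C_f$ nor $H_{>0}(\Phi C)$. Iterating proves the claim.

By the claim we may assume that $C$ is connective. Put $C^\dag=\RHom_A(C,A)[cm]$. The homology of $\Phi C$ has finite length, so $H_i(\Phi C^\dag)$ is the Matlis dual of $H_{-i}(\Phi C)$ and vanishes for $i>0$. Since $\p$ has height $cm+n-d$, the homology of $(C^\dag)_f$ lies in degree $d-n-j\ge0$. Apply the claim to $C^\dag$ and dualize back.
\end{proof}

Each of these complexes is isomorphic to a bounded complex of finitely generated modules killed by a power of $\p$. Replacing $\F$ by an uncountable subset, we may assume that a single power $\p^r$, with $r\ge2$, works for all $f$ and $j$. Put
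$$
O=A/\p^r,\qquad W=k\ltimes k[n],\qquad \Gamma=O\otimes_kW=O\ltimes O[n],
$$
and mark $\Gamma$ by the generator $u$ of $H_n(W)$. Tensoring the complexes of Proposition \ref{perfect} with $W$ over $k$ gives good $\Gamma$-modules $G(f,j)$ with
\begin{equation}\label{Gfj}
G(f,j)_f\cong Q_f[j]\otimes_kW\qquad(f\in\F,\ 0\le j\le d-n).
\end{equation}
Since $A_f$ and $Q_f$ are regular, the $\p$-adic filtration of $O_f$ has projective $Q_f$-modules as quotients.

The next lemma supplies the finiteness that we need from the cotangent complex of $W$.

\begin{lem}\label{derivation}
The morphism $\sigma:\LL_{W/k}\to k[n]$ corresponding to the identity of $W$ factors through a $W$-module $P$ that is an iterated extension of $W[n]$, $W[2n+1]$ and $W[3n+2]$.
\end{lem}

\begin{proof}
Grade $W$ by giving $u$ weight one. The triangle $k[n]\to W\to k$ gives a morphism $k\to k[n+1]$. Let $P$ be the fiber of the threefold composite
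$$
k[n]\to k[2n+1]\to k[3n+2]\to k[4n+3].
$$
It is an iterated extension of the required kind. The four copies of $k$ have weights $1,2,3,4$. Hence it suffices to show that $k\lt_W\LL_{W/k}$ has no homology in degree $3n+2$ and weight $3$, or none in degree $4n+3$ and weight $4$.

We build $W$ weight by weight, starting from $W_1=\Sym(k[n])$. Here and below symmetric powers are derived. For $w\ge2$, let $V_w$ be the weight $w$ part of $W_{w-1}$, and put $W_w=W_{w-1}\lt_{\Sym V_w}k$. Then $W_w\to W$ is an equivalence in weights at most $w$, and the weight $w$ part of $k\lt_W\LL_{W/k}$ is $V_w[1]$. The Koszul filtration of the $W_{w-1}$-module $W_w$ has quotients $\Sym^i(V_w[1])\otimes W_{w-1}$. Its first two quotients form the cone of the multiplication $V_w\otimes W_{w-1}\to W_{w-1}$.

Put $S_i=\Sym^i(k[n])$. Its homology is the reduced homology of the $i$th symmetric smash power of the $n$-sphere; see \cite{DP}. As $n$ is even, this vanishes above degree $in$ and is spanned in that degree by a class $\gamma_i$, with $\gamma_i\gamma_j=\binom{i+j}{i}\gamma_{i+j}$. We have $V_2=S_2$ and $V_3=\cone(S_2\otimes S_1\to S_3)$. Since $\gamma_2\gamma_1=3\gamma_3$, we get $H_{3n+1}(V_3)=0$ unless $p=3$. This settles the case $p\ne3$.

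Let $p=3$. Then $H_{3n+1}(V_3)$ is spanned by a class $v$ with boundary $\gamma_2\otimes\gamma_1$. Moreover $S_2=k[2n]$ and $\Sym^2(V_2[1])=0$. Thus the weight four part of $W_2$ is $V=\cone(S_2\otimes S_2\to S_4)$, and $H_{4n+2}(V)=0$. The class $vu\in H_{4n+1}(V)$ has boundary $2\gamma_2\otimes\gamma_2$, so it is nonzero. As $V_4=\cone(V_3\otimes S_1\to V)$, it follows that $H_{4n+2}(V_4)=0$.
\end{proof}

\begin{prop}\label{seed}
There are a connective perfect $O$-complex $L$ with a morphism $L\to O[n]$, a good algebra $R$, and morphisms of marked algebras
$$
R\to\Lambda=O\ltimes L\to\Gamma,
$$
such that $L_f$ is a projective $O_f$-module in degree zero for every $f\in\F$.
\end{prop}

\begin{proof}
Fix distinct $f_1,\dots,f_d\in\F$. Let $F_N$ consist of the terms of cohomological degrees $1,\dots,n$ in the Koszul cochain complex of $Q$ on $f_1^N,\dots,f_d^N$, placed in homological degrees $0,\dots,1-n$. The first Koszul differential is a morphism $\iota_N:Q\to F_N$. Put $L_N=O\lt_Q\fib(\iota_N)[n]$. This is connective and maps to $O[n]$. The Koszul complex is split exact over $Q_f$, so $(L_N)_f$ is projective in degree zero. We shall take $L=L_N$ for a large $N$. The colimit $F_\infty$ of the $F_N$ is a truncated \v Cech complex.

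Call a bounded $\Gamma$-module $Y$ {\it approximable} if every morphism to $Y$ from an object of $\Df(\Gamma)$ factors through a good module. Localizations of good modules are approximable by (D4), and so are direct summands of approximable modules.

Approximable modules are also closed under extensions. Indeed, let $Y_1\to Y\to Y_2$ be an extension of approximable modules, and let $X\to Y$ be given. Factor $X\to Y_2$ through a good module $G_2$, and put $X_1=\fib(X\to G_2)$. Factor the induced morphism $X_1\to Y_1$ through a good module $G_1$. Then $X\to Y$ factors through the homotopy pushout of $X\leftarrow X_1\to G_1$, which is an extension of $G_2$ by $G_1$.

By \eqref{Gfj} and the $\p$-adic filtration, $\Gamma_g[j]$ is approximable whenever $g$ is a nonempty product of the $f_i$ and $0\le j\le d-n=3n+1$. Let $P$ be as in Lemma \ref{derivation}. Then
$$
Y=(O\otimes_kP)\lt_QF_\infty[-1]
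$$
is an iterated extension of such modules. Hence the natural morphism $O\otimes_kP\to Y[1]$ factors through $G[1]$ for some good module $G$. Compose with $Y[1]\to O\lt_QF_\infty[n]$ and use (D4). We find that, for large $N$, the composite
\begin{equation}\label{factor}
O\otimes_kP\to O[n]\xrightarrow{\iota_N}O\lt_QF_N[n]
\end{equation}
factors through $O\otimes_kP\to G[1]$.

In the list of the entries of $b$, replace $b_{1m}$ by $b_{1m}-a_m$. Let $E$ be the derived quotient of $A$ by the $r$th powers of the resulting elements. Then $E$ maps to $O$, it is supported on $V(\p)$, and $\Phi E$ is discrete. So $R_0=E\otimes_kW$ is a good algebra. By (D1), the map $R_0\to\Gamma$ corresponds to a morphism $\theta:\LL_{R_0/A}\to O[n]$. This is induced by $\sigma$ through $\LL_{R_0/E}=E\otimes_k\LL_{W/k}$, so it factors through $O\otimes_kP$.

Let $\delta:\LL_{R_0/A}\to O\otimes_kP\to G[1]$ be the composite, and put $R=R_0^\delta$. It is good by Lemma \ref{basic}(3). By (D2) and the factorization of \eqref{factor}, the morphism $\iota_N\theta$ vanishes on $\LL_{R/A}$. Thus the restriction of $\theta$ lifts to $L_N$, and (D1) gives the map $R\to\Lambda$. We mark $\Lambda$ by the image of $u$.
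\end{proof}

We fix this $\Lambda$ for the rest of the paper. All $Q$-modules are regarded as $\Lambda$-modules through $\Lambda\to A/\p=Q$.

\begin{prop}\label{supply}
Let $\q\in U$, $e=\dim Q/\q$ and $0\le j<e$. There is a good $\Lambda$-module $G$ with the following properties.
\begin{enumerate}
\item[{\rm(1)}] $\kappa(\q)[j]$ is a direct summand of $G_\q$.
\item[{\rm(2)}] $H_l(G)$ has dimension at most $e$ for $l>0$, and has finite length for $l>j$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $f\in\F$. A morphism between localizations of objects of $\Df(\Lambda)$ lifts after multiplication by a unit of the localization. Hence localizations of good modules are closed under extensions. So are their direct summands, as one sees by extending a connecting morphism by zero.

Say that a pair $(i,l)$ {\it occurs} if $Q_f[i]\oplus Q_f[l]$ is the localization of a good $\Lambda$-module. The morphism $L_f\to O_f[n]$ is zero, so $\Lambda_f\to\Gamma_f$ factors through $O_f$. By \eqref{Gfj}, the pair $(i,i+n)$ occurs for $0\le i\le d-n$. If $(i,l)$ and $(i',l+1)$ occur, then an extension cancelling the second summands shows that $(i,i')$ occurs. Hence $(i,i+1)$ occurs for $0\le i<d-n$. The same rule passes from $(0,l)$ and $(l-2,l-1)$ to $(0,l-2)$. Since $n$ is even, $(0,0)$ occurs.

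Thus for each $0\le i\le d$ there is a good module $G$ such that $\pd_{Q_f}G_f\le i$ and $Q_f[i]$ is a summand of $G_f$. Write $(-)^*=\RHom_Q(-,Q)$, which is a duality on $\Df(\Lambda)$. The ring $\Lambda_f$ is discrete and is filtered by projective $Q_f$-modules, and so is the module $\Lambda_f^*$. Taking extensions, we may therefore replace $Q_f[i]$ by $\Lambda_f^*[i]$ in the assertion just made. Together with Lemma \ref{basic}, this shows that the class $\C=\{G^*[d]\mid G\text{ good}\}$ satisfies the hypotheses of Theorem \ref{approx}. Dualizing its conclusion, we see that every $X\in\Df(\Lambda)$ with $\pd_QX\le d$ fits into an exact triangle
\begin{equation}\label{dual}
G_1\to X'\to X\to G_1[1]
\end{equation}
with $G_1$ good and $H_{>0}(X')$ of finite length.

Put $h=d-e$. The module $\kappa(\q)[j]$ is an iterated extension of modules $Q_\q[i]$ with $j\le i\le j+h<d$. So it is a summand of $(G_0)_\q$ for some good module $G_0$. Let $N$ be the quotient of $Q$ by a regular sequence of length $h$ that generates $\q Q_\q$. Choose a morphism $N[j]\to G_0$ that is split injective at $\q$. Its cone $X$ has $\pd_QX\le d$, because $h+j+1\le d$. Form \eqref{dual} and put
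$$
G=\fib(G_0\to X\to G_1[1]).
$$
This is an extension of $G_0$ by $G_1$, hence good. The octahedral axiom gives an exact triangle $N[j]\to G\to X'\to N[j+1]$ whose first morphism lifts $N[j]\to G_0$. The lifting proves (1), and the triangle proves (2).
\end{proof}

\section{Finite acyclic closures}

We can now remove the higher homology of a good algebra.

\begin{thm}\label{discrete}
There is a discrete good algebra $R$ with a morphism of marked algebras $R\to\Lambda$.
\end{thm}

\begin{proof}
Good algebras mapping to $\Lambda$ exist by Proposition \ref{seed}. Suppose that none is discrete. To each such $R$ attach a triple $(e,s,\nu)$: here $e$ is the dimension of the $Q$-module $H_{>0}(R)$, $s\ge1$ is the largest degree with $\dim H_s(R)=e$, and $\nu$ is the number of $e$-dimensional components of the support of $H_s(R)$. Choose $R$ with lexicographically least triple. Let $\q$ be the generic point of one of these components, and put $\kappa=\kappa(\q)$.

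The top homology $H_s(R)_\q$ of $R_\q$ has finite length, so $\depth R_\q=-s$. Lemma \ref{basic}(2) gives $(d-e)+s=\pd_{Q_\q}R_\q\le d$. Hence $s\le e$, and in particular $\q\in U$.

Let $D$ be the truncation in degrees at most $s$ of the derived ring $R_\q\lt_{Q_\q}Q_\q/\q^NQ_\q$. For large $N$ the map $H_s(R)_\q\to H_s(D)$ is injective. To see this, represent $R_\q$ by a finite free $Q_\q$-complex. Then $H_s(R)_\q$ is a finite length submodule of the cokernel $M$ of the $(s+1)$st differential, so it meets $\q^NM$ trivially for large $N$.

The ring $H_0(D)$ is Artinian local with residue field $\kappa$. Choose a local ring $P$ of a polynomial algebra over $A$ and a map $P\to D$ that is surjective on $H_0$. Since $P$ is Cohen--Macaulay, a system of parameters in the kernel of $P\to H_0(D)$ is a regular sequence. The quotient $D'$ of $P$ by this sequence is therefore also the derived quotient, and $P\to D$ factors through the ordinary Artinian ring $D'$.

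The fiber $F$ of $D'\to D$ has homology of finite length, lying in degrees $0,\dots,s-1$. Put $j=\inf F$ and choose a surjection $H_j(F)\to\kappa$. By (D3) it defines a square-zero extension $D_1\to D$ of $D'$-algebras with fiber $\kappa[j]$. The fiber of $D'\to D_1$ is $\fib(F\to\kappa[j])$, whose homology has smaller length. Repeating this, we obtain a factorization
$$
D'=D_t\to\dots\to D_1\to D_0=D
$$
into square-zero extensions with fibers $\kappa[j]$, where $0\le j<s$.

We construct good algebras $R_t\to\dots\to R_0=R$ with compatible maps $R_i\to D_i$. Suppose that $R_i\to D_i$ is given. The class of $D_{i+1}\to D_i$ restricts to a morphism $\delta_0:\LL_{R_i/A}\to\kappa[j+1]$. There is only one $Q$-algebra map $R_i\to\kappa$, so $R_i$ acts on $\kappa$ through $\Lambda$. Since $j<s\le e$, Proposition \ref{supply} gives a good $\Lambda$-module $G$ and a morphism $\pi:G\to\kappa[j]$ that is split surjective at $\q$. By (D4), after multiplying $\pi$ by a unit of $Q_\q$, there is $\delta:\LL_{R_i/A}\to G[1]$ with $\pi[1]\delta=\delta_0$. The algebra $R_{i+1}=R_i^\delta$ is good by Lemma \ref{basic}(3), and it maps to $D_{i+1}$ by (D2).

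By Proposition \ref{supply}(2), the module $H_{>0}(R_t)$ has dimension at most $e$, and $H_l(R_t)\to H_l(R)$ is injective over $U$ for $l\ge s$. In particular $H_s(R_t)_\q\to H_s(D)$ is injective. But this map factors through $H_s(D')=0$. So $H_s(R_t)_\q=0$, and $R_t$ is either discrete or has a smaller triple than $R$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
Let $R$ be as in Theorem \ref{discrete}. It is module-finite over $Q$ with $R_{\rm red}=Q$. Hence it is local, essentially of finite type over $k$ and of dimension $d=4n+1$, and $S=R/(a)R$ is Artinian. That $R$ is good means that $\Tor^A(B,R)=S\oplus Su$, with $Su$ free of rank one in degree $n$. This proves Theorem B.

By \cite[Theorem 4]{Tate}, the $A$-module $B$ is resolved by adjoining variables $x_1,\dots,x_m$ and $y_1,\dots,y_c$ with $\partial x_j=a_j$ and $\partial y_i=\sum_jb_{ij}x_j$. Thus the algebra $T=R\langle x,y\rangle$ has homology $S\oplus Su$. Choose a cycle representing $u$, again written $u$. As $H_{2n}(T)=0$, we have $u^2=\partial v$ for some $v\in T$.

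Adjoin an exterior variable $z$ with $\partial z=u$. In the homology sequence of
$$
0\to T\to T\langle z\rangle\to T[n+1]\to0,
$$
the connecting map is multiplication by $u$. Hence $H(T\langle z\rangle)$ is $S$-free on $1$ and the class of the cycle $\omega=uz-v$, which has degree $2n+1$.

Adjoin a divided power variable $w$ with $\partial w=\omega$. Let $T_i$ be the subcomplex spanned over $T\langle z\rangle$ by $1,w,\dots,w^{(i)}$. Induction on $i$, using the homology sequence of $T_{i-1}\subset T_i$, shows that $H(T_i)$ is $S$-free on $1$ and $\omega w^{(i)}$. The latter is the boundary of $w^{(i+1)}$. Therefore $T\langle z,w\rangle$ is a resolution of $S$.

It remains to check that a minimal generating set was killed at each step. This is clear for $z$ and $w$. Let $\mathfrak n$ be the maximal ideal of $A$. Since $r\ge2$, there is a map of $A$-algebras $R\to O\to A/\mathfrak n^2$. The $a_j$ are linearly independent in $\mathfrak n/\mathfrak n^2$, so they minimally generate $(a)R$. The first Koszul homology of $a$ on $A/\mathfrak n^2$ is killed by $\mathfrak n$, and the cycles $\sum_jb_{ij}x_j$ are linearly independent in it. So they minimally generate $H_1(R\langle x\rangle)$. Hence $R\langle x,y,z,w\rangle$ is the acyclic closure of $R\to S$.
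\end{proof}

\begin{rem}
(1) The ideal $(a)R$ is not a quasi-complete intersection, so $\LL_{S/R}$ does not have projective dimension at most two; see \cite{AHS}. By \cite{Sc} its projective dimension is infinite. Thus in every positive characteristic a finite acyclic closure can coexist with infinite Andr\'e--Quillen dimension.

(2) No step in the proof of Theorems A and B requires the characteristic to be nonzero. Positive characteristic is, however, the reason for using simplicial rings. In a commutative DG algebra of characteristic $p$, the $p$th power of an element of even degree is a cycle that lifts to a cycle along every surjection. Its class could not be removed by the argument of Theorem \ref{discrete}.
\end{rem}

\end{document}
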